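\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsthm,amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{facts}{Facts}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\iprod}[2]{\langle #1,\,#2\rangle}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[weak and strong moments of unconditional vectors]{a note on weak and
strong moments of unconditional log-concave vectors, Sudakov minoration and
its dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

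\begin{abstract}
We prove that there is a universal constant $C$ such that for every
unconditional log-concave random vector $X$ in $\R^n$, every norm on $\R^n$
and every $p\ge1$,
\[
\left(\EE\|X\|^p\right)^{1/p}\le C\Big(\EE\|X\|+
\sup_{\|t\|_*\le1}\left(\EE|\iprod{t}{X}|^p\right)^{1/p}\Big).
\]
We also prove the Sudakov minoration and the dual Sudakov minoration for these
vectors, with universal constants. This settles the unconditional case of
conjectures of Lata{\l}a and of Mendelson, E.~Milman and Paouris. The
coordinates of $X$ may be dependent, and no symmetry is required of the norm.
\end{abstract}
\maketitle

\section{Introduction and main results}

We work in $\R^n$ with its usual scalar product $\iprod{\cdot}{\cdot}$ and
Euclidean norm $|\cdot|$. A random vector $X$ is \emph{log-concave} if it has
a log-concave density on the affine hull of its support. It is
\emph{unconditional} if its law does not change when the signs of any of its
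coordinates are reversed. For $p\ge1$ put
\[
\|t\|_{X,p}=\left(\EE|\iprod{t}{X}|^p\right)^{1/p},\qquad
Z_p(X)=\left\{z\,:\,\iprod{t}{z}\le\|t\|_{X,p}\text{ for all }t\right\},
\]
so that $Z_p(X)$ is the $L_p$-centroid body of $X$. For a non-empty bounded
set $T\sub\R^n$ put
\[
w(T)=\EE\sup_{t\in T}\iprod{t}{X},\qquad \sigma_p(T)=\sup_{t\in T}\|t\|_{X,p}.
\]
Write $N(A,B)$ for the least number of translates of $B$ which cover $A$. Let
$\|\cdot\|$ be a norm with unit ball $K$, and let $K^\circ$ be the polar body.
When $X$ is Gaussian, the following three inequalities are classical, with an
absolute constant $C$:
\begin{align}
\left(\EE\|X\|^p\right)^{1/p}&\le C\left(\EE\|X\|+\sigma_p(K^\circ)\right),
\label{eq:WS}\\
N\left(T,\,Cw(T)\,Z_p(X)^\circ\right)&\le e^{Cp},\label{eq:Sud}\\
N\left(Z_p(X),\,C\,\EE\|X\|\,K\right)&\le e^{Cp}.\label{eq:dual}
\end{align}
The first is the comparison of weak and strong moments. The second is
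Sudakov's minoration and the third is its dual, due to Pajor and
Tomczak-Jaegermann; see \cite{LT}.

Each of them has been conjectured to hold for all symmetric log-concave
vectors. Inequality \eqref{eq:WS} would follow from the infimum convolution
conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}, and is posed in
\cite{Lat11,Lat17}. It is known for independent coordinates \cite{LW}, for the
Euclidean norm, where it is a form of Paouris' theorem \cite{Pao,ALLOPT}, and
for $\ell_r^n$ with a constant depending on $r$ \cite{LS}. For general norms,
Lata{\l}a and Nayar \cite{LN} bounded the left hand side by
$C\sqrt{(n+p)/p}\,\sigma_p(K^\circ)$. Euclidean concentration estimates, such
as the recent logarithmic Sobolev inequality \cite{OAI}, measure deviations by
the Euclidean radius of $K^\circ$, which does not recover $\sigma_p(K^\circ)$
even for the uniform measure on a cube.

Inequality \eqref{eq:Sud} was conjectured by Lata{\l}a \cite{Lat14} and by
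Mendelson, E.~Milman and Paouris \cite{MMP}, after the case of independent
coordinates had been treated by Talagrand \cite{Tal93,Tal94} and Lata{\l}a
\cite{Lat97}. Inequality \eqref{eq:dual} was conjectured in \cite{MMP}, where
it is verified for ellipsoids and cubes.

To our knowledge, all three questions have remained open for unconditional
vectors. The closest results are Lata{\l}a's. He proved \eqref{eq:WS} for such
vectors with $\EE\|X\|$ replaced by the mean norm of a vector with independent
exponential coordinates, which may cost a factor $\log n$ \cite{Lat11}, and he
proved \eqref{eq:Sud} with a loss of $\log n$ \cite{Lat14}. Bednorz \cite{Bed}
studied \eqref{eq:Sud} under extra assumptions, among them negative
association. Here we obtain universal constants with no extra assumption.

\begin{thm}\label{thm:WS}
Let $X$ be an unconditional log-concave random vector in $\R^n$. Then
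\eqref{eq:WS} holds for every norm and every $p\ge1$, with a universal
constant $C$.
\end{thm}

\begin{thm}\label{thm:Sud}
Let $X$ be an unconditional log-concave random vector in $\R^n$. Then
\eqref{eq:Sud} and \eqref{eq:dual} hold for every bounded set, every norm and
every $p\ge1$, with a universal constant $C$.
\end{thm}

\noindent Only the value of $C$ in Theorem \ref{thm:WS} can be improved, since
neither $\EE\|X\|$ nor $\sigma_p(K^\circ)$ exceeds the left hand side. Both
theorems pass to linear images of $X$. We do not prove the conjectures for
general log-concave vectors.

One step, Proposition \ref{prop:level}, parallels the method by which Artstein-Avidan and Slomka \cite{AS}
proved a Santal\'o inequality for the polarity transform. For a geometric
convex function, that is, a non-negative convex function vanishing at the
origin, the polar of a single level set controls all the other level sets, and
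one may then integrate over the levels. We apply this to
\[
\varphi(a)=-\log\PP\left(|X_i|\ge|a_i|\text{ for all }i\right).
\]
It replaces the norm $\|t\|_{X,p}$ of a sparse vector by a single point $a$ of
the level set $\{\varphi\le p\}$. We then force $|X|$ to exceed $|a|$, and
transport the resulting law back to that of $|X|$. The transport destroys few
coordinates, and the part of $a$ which is destroyed has small entropy.

Several other ingredients have precedents. The reduction to sparse vectors and
the use of the points $a$ as witnesses appear in \cite{Lat14,Bed}. The
substitution behind Lemma \ref{lem:transport} is Klartag's \cite{Kl}, and
related transport inequalities are in \cite{CG}. Planting a pattern and
encoding the part of it which is lost is the idea behind the spread lemma
\cite{ALWZ,MNSZ} and the theorem of Park and Pham on selector processes
\cite{PP}, where the coordinates are independent.

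In Section \ref{sec:prelim} we study the level sets of $\varphi$ and construct
the coupling. The two halves of Theorem \ref{thm:Sud} are proven in Sections
\ref{sec:Sud} and \ref{sec:dual}, and Theorem \ref{thm:WS} is proven in
Section \ref{sec:WS}.

\section{Preliminary facts}\label{sec:prelim}

The letters $c,C,C_0,\dots$ denote positive universal constants. After
discarding vanishing coordinates and applying a diagonal map, we assume that
$\EE X_i^2=1$ for all $i$. By Fact \ref{f:Borell} below we may also assume
that $p$ is an integer. Put $\xi=(|X_1|,\dots,|X_n|)$ and let $\mu$ be its
law. The density of $\mu$ on $(0,\infty)^n$ is log-concave and non-increasing
in each variable. Products of vectors are taken coordinatewise, so $X$ has the
law of $\eps\xi$, where $\eps$ is an independent vector of uniform signs. For
a set $S$ of indices, $t_S$ agrees with $t$ on $S$ and vanishes elsewhere. For
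a real random variable, $\|\cdot\|_{L_p}$ is its $L_p$-norm.

Let $Q_p=\{y\in[-1,1]^n:|y|^2\le p\}$, and define
\[
\tau_p(v)=\max_{|S|\le p}\sum_{i\in S}|v_i|,\qquad
\kappa_p(v)=\max_{y\in Q_p}\iprod{v}{y}
=\min_{v=v'+v''}\left(\|v'\|_1+\sqrt p\,|v''|\right).
\]
For every positive integer $L$ we have
\begin{equation}\label{eq:kappa}
\tau_{Lp}\le\sqrt L\,\kappa_p,\qquad
\kappa_p\le\tau_{Lp}+\kappa_{Lp}/\sqrt L.
\end{equation}
For the first inequality take $y$ with $Lp$ entries equal to $\pm1/\sqrt L$.
For the second, split $y\in Q_p$ according to whether $|y_i|>1/\sqrt L$.

\begin{facts}
The following hold for $1\le p\le q$.
\begin{enumerate}[1.]
\item\label{f:Borell} \textup{(Borell \cite{Bor}.)} Every seminorm $F$
satisfies $\|F(X)\|_{L_q}\le C\frac qp\|F(X)\|_{L_p}$. Hence, by the
Paley--Zygmund inequality,
$\PP\left(F(X)\ge\frac12\|F(X)\|_{L_p}\right)\ge e^{-Cp}$. Also
$\EE\xi_i\ge c$ and $\EE|\log\xi_i|\le C$.
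\item\label{f:BN} \textup{(Bobkov--Nazarov \cite{BN}, with \cite{GK}.)}
$\|t\|_{X,p}\le C\left(\sqrt p\,|t|+p\|t\|_\infty\right)$.
\item\label{f:Rad} \textup{(Hitczenko \cite{Hit}, Dilworth and
Montgomery-Smith \cite{DMS}.)} $\kappa_p(t)\le C\|\iprod{t}{\eps}\|_{L_p}$,
and for bounded $T=-T$,
\[
\big\|\sup_{t\in T}\iprod{t}{\eps}\big\|_{L_p}\le
C\Big(\EE\sup_{t\in T}\iprod{t}{\eps}+\sup_{t\in T}\kappa_p(t)\Big).
\]
\item\label{f:Tal} \textup{(Talagrand \cite{Tal93}, see also \cite{Lat14}.)}
A bounded set $T$ has a subset of at most $e^p$ points such that every point
of $T$ is within $\kappa_p$-distance $C\,\EE\sup_{t\in T}\iprod{t}{\eps}$ of
one of them.
\end{enumerate}
\end{facts}

We write $\HH$ for Shannon entropy, $\II$ for mutual information and
$\DD(\nu)$ for the relative entropy of $\nu$ with respect to $\mu$, all with
natural logarithms; see \cite{CT}. Besides the chain rule and the data
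processing inequality, we use that for discrete $V$,
\begin{equation}\label{eq:comp}
\EE\,\DD\left(\law(Y\mid V)\right)=\DD\left(\law Y\right)+\II(V;Y).
\end{equation}
Since $\sum_{j\in\Z}e^{-|j|-1}<1$, a random integer vector $e$ supported in a
random set $S$ satisfies
\begin{equation}\label{eq:code}
\HH(e\mid S)\le\EE\left(\|e\|_1+|S|\right).
\end{equation}
Finally, let $t$ be uniform on a finite set $T$ whose points are at mutual
distances greater than $4r$ in some norm, and let $\hat t$ be at expected
distance at most $r$ from $t$. The point of $T$ nearest to $\hat t$ equals $t$
with probability at least $1/2$, so Fano's inequality gives
\begin{equation}\label{eq:Fano}
\log|T|\le2\,\II(t;\hat t)+2.
\end{equation}

We shall apply Fact \ref{f:Tal} conditionally on $\xi$, as follows. Let $T$ be
finite. To each value of $\xi$ attach, measurably, the at most $e^p$ points of
$T$ which Fact \ref{f:Tal} provides for the set $\{t\xi:t\in T\}$. Then for
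every random $t\in T$, however it depends on $\xi$, there is a random
$\bar t\in T$ with
\begin{equation}\label{eq:centre}
\HH(\bar t\mid\xi)\le p,\qquad
\EE\,\kappa_p\left((t-\bar t)\xi\right)\le Cw(T).
\end{equation}

\subsection{Level sets of the joint tail and their polars}

By Pr\'ekopa's theorem $\varphi$ is convex on the positive orthant. It is
non-decreasing in each $|a_i|$, so it is convex on $\R^n$, and $\varphi(0)=0$.
Its level sets $\underline K_s=\{\varphi\le s\}$, $s>0$, are convex bodies.
Let
\[
h_p(u)=\max\left\{\iprod{u}{a}:a\in\underline K_p\right\}
\]
be the norm whose unit ball is $\underline K_p^\circ$.

\begin{prop}\label{prop:level}
For all $u,a\in\R^n$,
\begin{equation}\label{eq:level}
\iprod{u}{a}\le h_p(u)\left(1+\varphi(a)/p\right).
\end{equation}
If $u$ has at most $k$ non-zero coordinates, where $k\ge p$, then
$\|u\|_{X,p}\le C\frac kp\,h_p(u)$. If it has at most $p$ non-zero
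coordinates, then $h_p(u)\le2e\,\|u\|_{X,p}$.
\end{prop}

\begin{proof}
Inequality \eqref{eq:level} expresses the inclusions
$\underline K_p^\circ\sub\{\varphi^\circ\le1/p\}\sub(1+s/p)\underline K_s^\circ$
of \cite[Proposition 2]{AS}, where $\varphi^\circ$ is the polarity transform.
It also follows directly, since by convexity
$a/(1+\varphi(a)/p)\in\underline K_p$.

For the other claims we may assume that $u\neq0$ has non-negative coordinates.
Suppose that $\iprod{u}{\xi}\ge2s>0$. Rounding the numbers $ku_i\xi_i/s$ down
loses at most $k$ in total. So there are integers $n_i\ge0$, indexed by the
support of $u$, with $\sum n_i=k$ and $\xi_i\ge a_i:=n_is/(ku_i)$. There are
at most $4^k$ such vectors $a$. Each has $\iprod{u}{a}=s$, so that
$\varphi(a)\ge ps/h_p(u)-p$ by \eqref{eq:level}. Thus
\[
\PP\left(\iprod{u}{\xi}\ge2s\right)\le4^k\exp\left(p-ps/h_p(u)\right),
\]
and integrating over the levels $s$ gives the second claim.

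For $a\in\underline K_p$, Markov's inequality gives
$\iprod{u}{a}\le e\|\iprod{u}{\xi}\|_{L_p}$. If the support of $u$ has at most
$p$ elements, all the signs $\eps_i$ on it are positive with probability at
least $2^{-p}$. Hence $\|\iprod{u}{\xi}\|_{L_p}\le2\|u\|_{X,p}$.
\end{proof}

\subsection{Planting a point of a level set}

\begin{lem}\label{lem:transport}
Probability measures $\nu_1,\nu_2$ with
$d:=\DD(\nu_1)+\DD(\nu_2)<\infty$ have a coupling $(Y,Z)$ such that
\[
\EE\left|\{i:Y_i>16Z_i\}\right|\le3d,\qquad
\EE\sum_{i\in S}\left|\log(Y_i/Z_i)\right|\le2d+3|S|
\quad\text{for every fixed }S.
\]
\end{lem}

\begin{proof}
Put $\gamma(y,z)=\sum_i2\log\cosh\left(\frac14\log(y_i/z_i)\right)$ on
$(0,\infty)^n\times(0,\infty)^n$. If $f$ is the density of $\mu$, then
$\sqrt\xi$ has density $g(u)=2^nf(u^2)\prod u_i$. As $f$ is non-increasing and
log-concave,
\[
f\Big(\big(\tfrac{u+v}2\big)^2\Big)\ge f\Big(\tfrac{u^2+v^2}2\Big)
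\ge\sqrt{f(u^2)f(v^2)}.
\]
Therefore
\[
g\big(\tfrac{u+v}2\big)^2\ge g(u)g(v)\prod_i\frac{(u_i+v_i)^2}{4u_iv_i}
=g(u)g(v)\,e^{\gamma(u^2,v^2)}.
\]
Let $F,G$ be bounded continuous functions with $F(y)+G(z)\le\gamma(y,z)$. The
Pr\'ekopa--Leindler inequality gives $\int e^Fd\mu\int e^Gd\mu\le1$, and so
$\int F\,d\nu_1+\int G\,d\nu_2\le d$ by the variational formula for relative
entropy. By Kantorovich duality there is a coupling with
$\EE\gamma(Y,Z)\le d$. It remains to note that
$2\log\cosh(\log2)>1/3$ and that $|s|\le4\log\cosh(s/4)+3$.
\end{proof}

\begin{lem}\label{lem:plant}
Let $U,V$ be discrete random variables of finite entropy, let $a\in\R^n$ be a
function of $V$, let $m\ge1$, and suppose that
$\theta:=\EE\varphi(a)/m<\infty$. Suppose also that we are given a coupling of
$U$ with $\xi\sim\mu$. Then the laws of $(U,V)$ and of $(U,\xi)$ extend to a
joint law of $(U,V,\xi,B)$, where $B$ is a set of indices, such that
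\[
|a_i|\le16m\,\xi_i\ \text{ for }i\notin B,\qquad
\EE|B|\le3\left(\theta+\HH(U)\right),\qquad
\II(V;\xi,B\mid U)\le\theta.
\]
\end{lem}

\begin{proof}
Given $(U,V)$, draw $Z$ from $\mu$ conditioned on the event that
$x_i\ge|a_i|/m$ for all $i$. This law has relative entropy
$\varphi(a/m)\le\varphi(a)/m$. By \eqref{eq:comp}, applied given $U$,
\[
\EE\,\DD\left(\law(Z\mid U)\right)+\II(V;Z\mid U)\le\theta.
\]
Also $\EE\,\DD(\law(\xi\mid U))=\II(U;\xi)\le\HH(U)$. For each value of $U$,
couple the conditional laws of $Z$ and $\xi$ by Lemma \ref{lem:transport}, and
let $\xi$ be independent of $V$ given $(U,Z)$. Put $B=\{i:Z_i>16\xi_i\}$. The
first two claims are immediate, and the third follows by data processing.
\end{proof}

We need two estimates for the entropy of small random sets. The second is a
form of Shearer's inequality \cite{CGFS} in which the observed positions may
depend on the data.

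\begin{lem}\label{lem:entropy}
Let $S$ be a random set of at most $k$ indices.
\begin{enumerate}[(a)]
\item Let $U,V$ be discrete. If $S$ is a function of $V$ and the set $B$ is a
function of a random variable $W$, then
$\HH(U,S\cap B)\le\HH(U)+\II(V;W\mid U)+k+\EE|B|$.
\item If $J\sub S$ is random and $\PP(i\in J\mid S)\ge1/2$ for every $i\in S$,
then $\HH(S)\le2\HH(J)+2k$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $J=S\cap B$. Then
\[
\HH(J\mid U)\le\II(V,J;W\mid U)+\HH(J\mid W)
\le\II(V;W\mid U)+\HH(J\mid V)+\HH(J\mid W).
\]
The last two terms are at most $k$ and $\EE|B|$, since a set of $j$ elements
has fewer than $e^j$ subsets when $j\ge1$.

(b) List $S$ in increasing order and pad the list with a dummy symbol, to get
a word $s=(s_1,\dots,s_k)$. Let $A$ be the set of positions occupied by
elements of $J$ or by the dummy. The pair $(A,s_A)$ is determined by $(A,J)$,
so its entropy is at most $\HH(J)+k$. Let $r$ be its probability mass
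function, and let $\pi_j(s)$ be the conditional probability of $s_j$ given
$s_1,\dots,s_{j-1}$. The probability of $(A,s)$ is at most
$\prod_j\pi_j(s)$, so
\[
\EE\,\frac{r(A,s_A)}{\prod_{j\in A}\pi_j(s)}
\le\sum_{A}\sum_{s}r(A,s_A)\prod_{j\notin A}\pi_j(s)\le1.
\]
For the last inequality fix $(A,s_A)$ and sum over the other letters from
right to left. Jensen's inequality now gives
$\EE\sum_{j\in A}\log(1/\pi_j(s))\le\HH(A,s_A)$. Since
$\PP(j\in A\mid s)\ge1/2$, the left hand side is at least $\HH(S)/2$.
\end{proof}

\section{Sudakov minoration for unconditional vectors}\label{sec:Sud}

\begin{prop}\label{prop:Sud}
Every bounded set $T\sub\R^n$ has a subset of at most $e^{Cp}$ points such
that every point of $T$ is within $\|\cdot\|_{X,p}$-distance $Cw(T)$ of one of
them.
\end{prop}

\begin{proof}
If $w(T)=0$ then $T$ is a single point. Otherwise rescale $T$ so that
$w(T)=p$. Jensen's inequality, the bound $\EE\xi_i\ge c$ and the contraction
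principle \cite{LT} give $\EE\sup_T\iprod{t}{\eps}\le Cp$. By Fact
\ref{f:Tal}, $T$ is a union of at most $e^p$ pieces of $\kappa_p$-radius $Cp$.
We treat each piece separately and translate it, which does not change $w$.
We may thus assume that $w(T)\le p$ and that $\kappa_p\le Cp$ on $T$. By the
formula for $\kappa_p$ as a minimum, there is an integer $p\le k\le Cp$ with
\begin{equation}\label{eq:k}
\sum_i\min\left(|t_i|,t_i^2\right)\le k\qquad\text{for all }t\in T.
\end{equation}
Let $T'$ be any finite subset of $T$, and let $t$ be uniform on $T'$. We shall
find a random vector $\hat t$ with
\begin{equation}\label{eq:goal}
\HH(\hat t)\le Cp,\qquad\EE\|t-\hat t\|_{X,p}\le C_1p.
\end{equation}
Applying this and \eqref{eq:Fano} to a maximal subset of $T$ whose points are
at distances greater than $4C_1p$ will complete the proof. Put
$S=S(t)=\{i:|t_i|\ge2\}$, so that $|S|\le k$.

\emph{Step 1.} Fix a map $t\mapsto a(t)\in\underline K_p\cap\R^n_+$ on $T'$.
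We claim that there is a random $J\sub S$ with
\begin{equation}\label{eq:J}
\II(t;J)\le C_2p,\qquad\EE\sum_{i\in S\setminus J}|t_i|a_i(t)\le C_2p.
\end{equation}
Apply Lemma \ref{lem:plant} with $V=t$, $m=1$ and $U$ constant, and take
$\bar t\in T'$ as in \eqref{eq:centre}. Put
\[
B'=B\cup\{i:|\bar t_i|\ge1\},\qquad J=S\cap B',\qquad W=(\xi,B,\bar t).
\]
Then $\II(t;W)\le2p$ and $\EE|B'|\le3p+k$, so $\HH(J)\le Cp$ by Lemma
\ref{lem:entropy}(a). For $i\in S\setminus J$ we have
$|t_i|\le2|t_i-\bar t_i|$ and $a_i(t)\le16\xi_i$. The sum in \eqref{eq:J} is
therefore at most $32\,\tau_k((t-\bar t)\xi)$, whose expectation is at most
$Cp$ by \eqref{eq:kappa} and \eqref{eq:centre}.

\emph{Step 2.} The conditional laws of $J\sub S$ given $t$ which satisfy
$\II(t;J)\le C_2p$ form a compact convex set, because mutual information is
convex in the conditional law. The maps $a(\cdot)$ also form a compact convex
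set, and the expectation in \eqref{eq:J} is bilinear. By the minimax theorem a
single $J$ satisfies \eqref{eq:J} for all $a(\cdot)$. Let
\[
S^*=S^*(t)=\left\{i\in S:\PP(i\in J\mid t)\ge1/2\right\}.
\]
An index in $S\setminus S^*$ lies outside $J$ with conditional probability
greater than $1/2$. Maximizing over $a(\cdot)$ thus gives
$\EE h_p(t_{S\setminus S^*})\le2C_2p$. By Proposition \ref{prop:level},
\begin{equation}\label{eq:rest}
\EE\|t_{S\setminus S^*}\|_{X,p}\le Cp.
\end{equation}

\emph{Step 3.} Since $J\cap S^*\sub J\sub S$, we have
$\HH(J\cap S^*)\le\HH(J)+k\le\II(t;J)+2k$. Lemma \ref{lem:entropy}(b), applied
to $S^*$ and $J\cap S^*$, gives $\HH(S^*)\le Cp$. Let $\hat t$ be obtained by
rounding the coordinates of $t_{S^*}$ to integers, towards zero. By
\eqref{eq:k} we have $\|\hat t\|_1\le k$, so $\HH(\hat t)\le Cp$ by
\eqref{eq:code}. The vector $r=t-\hat t-t_{S\setminus S^*}$ satisfies
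$\|r\|_\infty\le2$ and $|r|^2\le2k$, so $\|r\|_{X,p}\le Cp$ by Fact
\ref{f:BN}. Together with \eqref{eq:rest} this proves \eqref{eq:goal}.
\end{proof}

\begin{rem*}
The minoration is often stated as follows: if $|T|\ge e^p$ and
$\|t-s\|_{X,p}\ge A$ for all distinct $s,t\in T$, then $w(T)\ge cA$. For large
$p$ this follows from Fact \ref{f:Borell} and Proposition \ref{prop:Sud},
applied with a small multiple of $p$ in place of $p$. For bounded $p$ it
follows from Fact \ref{f:Borell} and the identity
$w(\{s,t\})=\frac12\|t-s\|_{X,1}$.
\end{rem*}

\section{Dual Sudakov minoration for unconditional vectors}\label{sec:dual}

\begin{prop}\label{prop:dual}
For every norm $\|\cdot\|$ with unit ball $K$, we have
$N\left(Z_p(X),C\,\EE\|X\|\,K\right)\le e^{Cp}$.
\end{prop}

\begin{proof}
We first decompose the points of $Z_p(X)$. Given $t$, let $S$ index its $p$
largest coordinates in absolute value, and put $r=t-t_S$. Then
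$p\|r\|_\infty\le\kappa_p(t)$. Also $\sqrt p\,|r|\le\kappa_p(t)$, since either
$\sqrt p\,|r|\le p\|r\|_\infty$ or $\sqrt p\,r/|r|\in Q_p$. Fact \ref{f:BN}
and Proposition \ref{prop:level} give
$\|t\|_{X,p}\le C(\kappa_p(t)+h_p(t_S))$. Passing from support functions to
bodies,
\[
Z_p(X)\sub C_3\left(Q_p+\conv\mathcal L\right),
\]
where $\mathcal L$ consists of the points of $\underline K_p$ with at most $p$
non-zero coordinates. For $a\in\mathcal L$, the same two results give
$\|a\|_1\le h_p(\operatorname{sign}a)\le Cp$. Hence
$\conv\mathcal L\sub\underline K_p\cap\{\|a\|_1\le Cp\}$. Round the points of
this set to integer vectors, towards zero. We obtain an integer $k\le Cp$ such
that every $z\in Z_p(X)$ may be written as
\[
z=C_3(2y+a),\qquad y\in Q_k,\quad a\in\Z^n,\quad\|a\|_1\le k,\quad
\varphi(a)\le p.
\]

Let $z$ be uniform on a finite subset of $Z_p(X)$, and fix such a
decomposition for each of its values. Apply Lemma \ref{lem:plant} with $V=z$,
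$m=1$ and $U$ constant. Since $a$ has at most $k$ non-zero coordinates,
$a-a_B=16\,\xi y'$ for some $y'\in Q_k$. Given $(z,\xi,B)$, let $\eta,\eta'$
be independent vectors of independent signs with means $y,y'$, and put
\[
\hat z=C_3\left(2\eta+16\,\xi\eta'+a_B\right).
\]
The conditional law of $\eta$ has relative entropy at most $|y|^2\le k$ with
respect to uniform signs, and the same holds for $\eta'$. By the chain rule
and \eqref{eq:code},
\[
\II(z;\hat z)\le\II(z;\xi,B)+\HH(a_B\mid B)+2k\le p+(k+3p)+2k\le Cp.
\]
Symmetrization and the contraction principle give
$\EE\|\xi(\eta'-y')\|\le2\,\EE\|\eps\xi\|=2\,\EE\|X\|$ and
$\EE\|\eta-y\|\le2\,\EE\|\eps\|\le C\,\EE\|X\|$. So
$\EE\|z-\hat z\|\le C_4\EE\|X\|$. By \eqref{eq:Fano}, a subset of $Z_p(X)$
whose points are at distances greater than $4C_4\EE\|X\|$ has at most $e^{Cp}$
elements. A maximal such subset gives the covering.
\end{proof}

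\section{Weak and strong moments of unconditional vectors}\label{sec:WS}

For a bounded set $T$ put
\[
A_p(T)=\big\|\sup_{t\in T}\tau_p(t\xi)\big\|_{L_p},\qquad
M_p(T)=\big\|\sup_{t\in T}\kappa_p(t\xi)\big\|_{L_p},
\]
so that $A_p(T)\le M_p(T)$. The main step is the following estimate, in which
Lemma \ref{lem:plant} is used at all scales of entropy with the same $\xi$.

\begin{prop}\label{prop:sparse}
For every bounded set $T$ and every positive integer $L$,
\[
A_p(T)\le C\left(w(T)+L\,\sigma_p(T)+M_p(T)/\sqrt L\right).
\]
\end{prop}

\begin{proof}
By monotone convergence we may assume that $T$ is finite. Put
$F(x)=\max_T\tau_p(tx)$, and let $Y$ have the law $\mu$ conditioned on
$\{F\ge A_p(T)/2\}$. By Fact \ref{f:Borell}, $\DD(\law Y)\le Cp$. Choose
$t\in T$ and a set $S$ of at most $p$ indices, as functions of $Y$, so that
$F(Y)=\sum_{i\in S}|t_i|Y_i$. For a random set $S'\sub S$, coupled with $Y$ in
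any way, define
\[
v(S')=\EE\sum_{i\in S'}|t_i|Y_i,\qquad
\Psi(q)=\sup\left\{v(S'):S'\sub S,\ \HH(S')\le q\right\}.
\]
The function $\Psi$ is non-decreasing, and for $q\ge n$ it equals
$\EE F(Y)\ge A_p(T)/2$.

\emph{Step 1.} Let $S'\sub S$ have $\HH(S')\le q$, where $q\ge p$. Let $a$ be
obtained from $Y_{S'}$ by rounding its non-zero coordinates down to integer
powers of $2$. We claim that
\begin{equation}\label{eq:round}
\HH(a)\le C_0q,\qquad\EE\varphi(a)\le C_0q.
\end{equation}
By \eqref{eq:comp}, $\EE\,\DD(\law(Y\mid S'))\le Cq$. Couple each of these
conditional laws with $\mu$ by Lemma \ref{lem:transport}. Since
$\EE|\log\xi_i|\le C$, we get $\EE\sum_{i\in S'}|\log Y_i|\le Cq$. Then
\eqref{eq:code}, applied to the exponents of $a$, gives $\HH(a)\le Cq$. Given
$a$, the law of $Y$ is carried by a set of $\mu$-measure $e^{-\varphi(a)}$, so
its relative entropy is at least $\varphi(a)$. By \eqref{eq:comp} again,
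$\EE\varphi(a)\le\DD(\law Y)+\HH(a)\le Cq$, as claimed.

By unconditionality $\|t_S\|_{X,p}\le\|t\|_{X,p}$. Hence Proposition
\ref{prop:level} gives
\[
\sum_{i\in S'}|t_i|Y_i\le2\sum_{i\in S}|t_i|a_i
\le4e\,\sigma_p(T)\left(1+\varphi(a)/p\right).
\]
Taking expectations,
\begin{equation}\label{eq:Psi}
\Psi(q)\le C\,\tfrac qp\,\sigma_p(T)\qquad\text{for }q\ge p.
\end{equation}

\emph{Step 2.} Put $R=12C_0+3$ and $m=R^2$. Fix $q_0\ge Lp$, a positive
integer $N$ and $\delta>0$, and put $q_j=R^{2j}q_0$. For $1\le j\le N$ choose
$S_j\sub S$ with $\HH(S_j)\le q_j$ and $v(S_j)\ge\Psi(q_j)-\delta$. We take
these sets conditionally independent given $Y$. Let $a^j$ be the rounding of
$Y_{S_j}$, so that $S_j$ is the support of $a^j$. Put $U_j=(a^1,\dots,a^j)$,
with $U_0$ constant. By \eqref{eq:round},
\[
\HH(U_j)\le2C_0q_j,\qquad\EE\varphi(a^j)/m\le C_0q_{j-1}.
\]

We construct a coupling with $\xi\sim\mu$ by induction. Suppose that the joint
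law of $(\xi,U_{j-1},B_1,\dots,B_{j-1})$ has been defined. Apply Lemma
\ref{lem:plant} with $U=U_{j-1}$ and $V=a=a^j$. Adjoin the resulting pair
$(a^j,B_j)$, conditionally independently of the earlier variables given
$(\xi,U_{j-1})$. After $N$ steps adjoin $Y$, using its conditional law given
$U_N$. Then $(Y,U_N)$ has its original law, and for every $j$,
\begin{equation}\label{eq:chain}
Y_i\le32m\,\xi_i\ \text{ for }i\in S_j\setminus B_j,\qquad
\EE|B_j|\le9C_0q_{j-1},\qquad
\II(a^j;\xi,B_j\mid U_{j-1})\le C_0q_{j-1}.
\end{equation}

\emph{Step 3.} Take $\bar t$ as in \eqref{eq:centre}. Let $B^*$ index the $Lp$
largest coordinates of $\bar t\xi$ in absolute value, or all of them if
$n\le Lp$. Put $J_j=S_j\cap(B_j\cup B^*)$. Lemma \ref{lem:entropy}(a) with
$W=(\xi,B_j,\bar t)$ gives
\[
\HH(U_{j-1},J_j)\le2C_0q_{j-1}+(C_0q_{j-1}+p)+p+(9C_0q_{j-1}+Lp)\le Rq_{j-1}.
\]
The set $E_j=S_1\cup\dots\cup S_{j-1}\cup J_j\sub S$ is a function of
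$(U_{j-1},J_j)$, so $v(E_j)\le\Psi(Rq_{j-1})$. The sets $G_j=S_j\setminus E_j$
are pairwise disjoint, and therefore their union $G$ satisfies
\[
v(G)\ge\sum_{j=1}^N\left(\Psi(q_j)-\Psi(Rq_{j-1})\right)-N\delta.
\]
On the other hand, $G$ has at most $p$ elements and is disjoint from $B^*$. By
\eqref{eq:kappa},
\[
\sum_{i\in G}|\bar t_i|\xi_i\le\tau_{Lp}(\bar t\xi)/L
\le\kappa_p(\bar t\xi)/\sqrt L.
\]
By \eqref{eq:chain}, $Y_i\le32m\,\xi_i$ on $G$. Using \eqref{eq:centre} we get
\[
v(G)\le32m\,\EE\left(\kappa_p((t-\bar t)\xi)+\kappa_p(\bar t\xi)/\sqrt L\right)
\le C\left(w(T)+M_p(T)/\sqrt L\right).
\]
Letting $\delta\to0$ and then $N\to\infty$, we obtain
\[
\sum_{j\ge1}\left(\Psi(R^{2j}q_0)-\Psi(R^{2j-1}q_0)\right)
\le C\left(w(T)+M_p(T)/\sqrt L\right).
\]
Add this inequality for $q_0=Lp$ and for $q_0=RLp$. The left hand sides
telescope to $\EE F(Y)-\Psi(RLp)$, and \eqref{eq:Psi} completes the proof.
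\end{proof}

\begin{prop}\label{prop:M}
For every bounded set $T$, we have $M_p(T)\le C\left(w(T)+\sigma_p(T)\right)$.
\end{prop}

\begin{proof}
Keep $X$ fixed, and let $\beta$ be the least constant for which the inequality
holds for all $T$ and all positive integers $p$. We have $\beta\le n$, since
$\kappa_p\le\|\cdot\|_1$ and $|t_i|\,\|X_i\|_{L_p}\le\|t\|_{X,p}$.

Fix $T$, $p$ and a positive integer $L$, and put $k=Lp$. By Proposition
\ref{prop:Sud}, $T\sub T_0+T_1$, where $T_0\sub T$ has at most $e^{Ck}$ points
and
\[
T_1=\left\{t\in T-T:\|t\|_{X,k}\le Cw(T)\right\}.
\]
Facts \ref{f:Rad} and \ref{f:Borell} give
$\|\kappa_p(t\xi)\|_{L_k}\le C\|t\|_{X,k}\le CL\,\sigma_p(T)$ for $t\in T$.
Hence
\[
M_p(T_0)\le|T_0|^{1/k}\max_{t\in T_0}\|\kappa_p(t\xi)\|_{L_k}
\le CL\,\sigma_p(T).
\]
Next, $w(T_1)+\sigma_k(T_1)\le Cw(T)$, so $M_k(T_1)\le C\beta w(T)$. By
\eqref{eq:kappa} and Proposition \ref{prop:sparse}, with $k$ in place of $p$,
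\[
M_p(T_1)\le A_k(T_1)+M_k(T_1)/\sqrt L\le C\left(L+\beta/\sqrt L\right)w(T).
\]
Since $M_p(T)\le M_p(T_0)+M_p(T_1)$, it follows that
$\beta\le C_5(L+\beta/\sqrt L)$. Taking $L=\lceil4C_5^2\rceil$ gives
$\beta\le2C_5L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WS}]
Put $T=K^\circ$, so that $w(T)=\EE\|X\|$, and put $b(x)=\EE\|\eps x\|$. Then
$b$ is an unconditional norm and $\EE b(\xi)=w(T)$. Applying Fact \ref{f:Rad}
conditionally on $\xi$ gives
\begin{equation}\label{eq:last}
\left(\EE\|X\|^p\right)^{1/p}\le C\left(\|b(\xi)\|_{L_p}+M_p(T)\right).
\end{equation}
Let $Y$ have the law $\mu$ conditioned on $\{b\ge\frac12\|b(\xi)\|_{L_p}\}$.
By Fact \ref{f:Borell} its density with respect to $\mu$ is at most $e^{Cp}$.
Couple $Y$ with $\xi\sim\mu$ by Lemma \ref{lem:transport}, and put
$B=\{i:Y_i>16\xi_i\}$. By Markov's inequality, for a large enough universal
integer $C_6$, each of the events
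\[
b(\xi)\le4w(T),\qquad|B|\le C_6p,\qquad
\sup_{t\in T}\tau_p(tY)\le C_6A_p(T)
\]
has probability at least $3/4$. For the third event we use the $p$-th moment
and the bound on the density. At an outcome where all three hold,
\[
\tfrac12\|b(\xi)\|_{L_p}\le b(Y)
\le16\,b(\xi)+\sup_{t\in T}\sum_{i\in B}|t_i|Y_i
\le64\,w(T)+C_6^2A_p(T).
\]
Since $A_p(T)\le M_p(T)$, the theorem follows from \eqref{eq:last} and
Proposition \ref{prop:M}.
\end{proof}

\end{document}
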